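\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\co{\colon\thinspace}
\def\ep{\epsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\W{\mathcal{W}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}

\title{On the Superpotentials of Displaceable Monotone Lagrangian Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
The superpotential of a displaceable monotone Lagrangian torus is known to have no critical points. We show that displaceability also constrains its global geometry: every fiber has vanishing intersection form, and hence geometric genus zero. For tori in $\C^n$ the same holds for the quotient of the zero fiber by scaling. In particular, the mirror curve of every monotone Lagrangian torus in $\R^6$ has genus zero. We also prove that a monotone torus in any closed symplectic manifold is nondisplaceable if the Newton polytope of its superpotential contains the origin in its interior, with no hypothesis on critical points. These results come from a characteristic class of the Floer complex, viewed as a matrix factorization. The class is invariant under Hamiltonian isotopy, although it is not invariant under homotopy equivalence of matrix factorizations.
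\end{abstract}

\maketitle

\section{Introduction}

One of the first questions to ask about a closed Lagrangian submanifold $L$ of a symplectic manifold $(M,\omega)$ is whether it is \emph{displaceable}, that is, whether $\phi(L)\cap L=\varnothing$ for some Hamiltonian diffeomorphism $\phi$. The question is of particular interest when $L$ is \emph{monotone}, meaning that the area and Maslov homomorphisms on $\pi_2(M,L)$ satisfy $I_\omega=\lambda I_\mu$ for some $\lambda>0$. Oakley and Usher \cite{OU} discovered that monotone Lagrangians in projective spaces and quadrics can be displaceable. None of their displaceable examples is a torus, and those members of their families whose nondisplaceability they establish or recall are all tori. In $\C^n$, on the other hand, every torus is displaceable, and one would like to know what this forces upon its invariants.

This paper addresses both situations. Throughout, $M$ has dimension $2n\geq 4$ and is either closed or convex at infinity, and $L\subset M$ is a monotone Lagrangian torus with an orientation and a spin structure. Let
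\[ \T=\Hom(H_1(L;\Z),\C^*)\cong(\C^*)^n \]
be the space of rank one local systems on $L$. The \emph{superpotential} of $L$ is the Laurent polynomial
\[ \W\co\T\to\C,\qquad \W(x)=\sum_{I_\mu(A)=2}\nu(A)\,x(\partial A), \]
where $\nu(A)\in\Z$ counts pseudoholomorphic disks in the class $A$ whose boundary passes through a generic point of $L$. The Floer homology of $L$ with coefficients in $x$ is nonzero exactly when $x$ is a critical point of $\W$ (see \cite{CO} and \cite[Proposition 3.3.1]{BC}). Thus
\begin{equation}\label{nocrit}
\text{if $L$ is displaceable then $\W$ has no critical points.}
\end{equation}
This is all that the Floer homology groups of $L$ with these coefficients can say about displaceability. We will see that the Floer complex says considerably more.

\subsection{Results in dimension six}
Let $L\subset\C^n$. The Maslov index of a disk then depends only on its boundary, and $\W\neq 0$ by (\ref{nocrit}). We may therefore choose coordinates $\T=\C^*\times\T_0$, with $\T_0\cong(\C^*)^{n-1}$, in which
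\[ \W(z,p)=zP(p) \]
for a Laurent polynomial $P$. The hypersurface $V_L=\{P=0\}\subset\T_0$ is the quotient of $\W^{-1}(0)$ by scaling, and is an invariant of $L$. When $n=3$ we call it the \emph{mirror curve} of $L$. Condition (\ref{nocrit}) says precisely that $V_L$ is smooth.

Monotone tori in $\C P^2$ have recently been classified \cite{CP2}, but no classification is available in dimension six. The product torus in $\R^6$ has $P=1+x+y$, and the Chekanov torus \cite{Ch} has $P=1$. Auroux \cite{Au} constructed infinitely many monotone tori in $\R^6$, which in suitable coordinates have $P=y+(1+x)^k$. Further infinite families arise from Vianna's tori \cite{Vi} and from the constructions of \cite{Br}, \cite{CHW}. The curves just displayed are rational, whereas smoothness allows any genus. We prove that positive genus never occurs.

\begin{theorem}\label{mainr6}
If $L\subset\R^6$ is a monotone Lagrangian torus, then every component of its mirror curve has genus zero.
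\end{theorem}

For example, $z(1+x^3+y^2)$ has no critical points over any field, so the vanishing of Floer homology does not prevent it from being the superpotential of a torus in $\R^6$. Theorem \ref{mainr6} does. More generally, the theorem shows that repeated factors, like the one in Auroux's examples, are unavoidable for all but the thinnest polygons.

\begin{cor}\label{edges}
Let $L\subset\R^6$ be a monotone Lagrangian torus with superpotential $zP(x,y)$. If the Newton polygon of $P$ has an interior lattice point, then the restriction of $P$ to some edge, viewed as a polynomial in one variable, has a repeated root in $\C^*$.
\end{cor}

\subsection{Results in arbitrary dimension}
Let $F$ be a smooth complex variety of pure dimension $d$. Its \emph{intersection form} is the intersection pairing on $H_d(F;\Q)$. We write $p_g(F)$ for the dimension of the space of holomorphic $d$-forms on a smooth projective compactification of $F$. Theorem \ref{mainr6} is the case $n=3$ of the second part of the following.

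\begin{theorem}\label{mainfibers}
Let $L\subset M$ be a displaceable monotone Lagrangian torus.
\begin{itemize}
\item[(i)] For every $t\in\C$, the fiber $F_t=\W^{-1}(t)$ has identically zero intersection form, and $p_g(F_t)=0$.
\item[(ii)] If $M=\C^n$ with $n\geq3$, then $V_L$ has identically zero intersection form, and $p_g(V_L)=0$.
\end{itemize}
\end{theorem}

Mirror symmetry predicts that the superpotential of a monotone torus in a Fano manifold has Calabi--Yau fibers, which Theorem \ref{mainfibers} shows to be incompatible with displaceability. This leads to a criterion that involves only the list of classes with $\nu(A)\neq 0$ and the cancellations among them.

\begin{theorem}\label{mainnewton}
Let $L\subset M$ be a monotone Lagrangian torus, and suppose that the origin is an interior point of the Newton polytope of $\W$. Then $L$ is nondisplaceable. Moreover, if $\phi$ is a Hamiltonian diffeomorphism such that $\phi(L)$ is transverse to $L$, then $\phi(L)\cap L$ contains at least $2n$ points.
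\end{theorem}

If the coefficients of $\W$ are positive, or if $\W$ is nondegenerate along the faces of its Newton polytope, then the hypothesis of Theorem \ref{mainnewton} yields a critical point and nondisplaceability is already known. In general the superpotentials of exotic tori are highly degenerate, and critical points can escape to infinity. Even for a monotone torus in a toric manifold it is not known whether a critical point must exist. Faisal \cite{Fa} records this question while proving, by other means, that such a torus meets the monotone toric fiber. Theorem \ref{mainnewton} makes no assumption on the ambient manifold, on signs, or on nondegeneracy. For instance, the Newton polytope of the torus $L^P_{1,1}\subset\C P^3$ of \cite{OU} is a pyramid over a parallelogram with the origin in its interior, so its nondisplaceability can be read off without solving any equations.

All of these results follow from one statement. Call a pair $(\Gamma,\Gamma')$ of rational singular $n$-chains in $\T$ \emph{admissible} if
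\[ \re\W(x)>\re\W(y)\quad\text{for all }(x,y)\in(\partial\Gamma\times\Gamma')\cup(\Gamma\times\partial\Gamma'), \]
where chains are identified with their supports. Neither chain then meets the boundary of the other, so the intersection number $\Gamma\cdot\Gamma'$ is defined. The model example is the pair of ascending and descending Lefschetz thimbles at a nondegenerate critical point. However, admissible pairs with nonzero intersection number can exist when there are no critical points at all.

\begin{theorem}\label{mainpair}
Suppose that $\W$ is nonconstant and that there is an admissible pair with $\Gamma\cdot\Gamma'\neq0$. Then every Hamiltonian image of $L$ that is transverse to $L$ meets it in at least $2n$ points. In particular $L$ is nondisplaceable.
\end{theorem}

\subsection{Outline of the paper and additional remarks}
In Section \ref{mf} we attach a cohomology class to a matrix factorization and prove two lemmas about it. Section \ref{floer} applies these to the Floer complex and proves Theorem \ref{mainpair}. The remaining sections construct admissible pairs and use no symplectic geometry. Theorem \ref{mainfibers} is proven in two parts, as consequences of Propositions \ref{fibers} and \ref{homog}, and Theorem \ref{mainnewton} is proven in Section \ref{newton}.

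The idea is as follows. With independent local systems $x$ and $y$ on the two boundary components of a strip, the Floer differential satisfies $d^2=\W(x)-\W(y)$. It is therefore an invertible matrix wherever $\re\W(x)>\re\W(y)$, and this family of invertible matrices has a characteristic class. A contractible factorization may well have nonzero class. But monotonicity forces the chain homotopies associated to a short Hamiltonian isotopy to be \emph{nilpotent}, and this turns out to be enough to keep the class constant. For a small Hamiltonian the class is the Thom class of the diagonal in $\T\times\T$, while for a displacing Hamiltonian it is zero.

Several ingredients have precedents. The use of the Floer complex as a matrix factorization over the space of local systems is developed by Cho, Hong and Lau \cite{CHL}. Topological $K$-theory classes of matrix factorizations are studied by Brown \cite{Bro}, following Atiyah, Bott and Shapiro \cite{ABS}. Using the action filtration to show that continuation maps are better than arbitrary homotopy equivalences is familiar from work on Whitehead torsion, for example \cite{AK}. Deducing the absence of holomorphic forms from the vanishing of a diagonal class is modeled on the argument of Bloch and Srinivas \cite{BS}.

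We do not classify the superpotentials that occur in $\R^6$. Nor do we decide whether a Fano manifold can contain a displaceable monotone torus; Theorem \ref{mainnewton} shows that the superpotential of such a torus would have all of its exponents in a closed half-space (see Remark \ref{period}).

\section{A characteristic class of matrix factorizations}\label{mf}

Let $Y$ be a manifold, let $w\co Y\to\C$ be continuous, and assume that
\[ \Omega=\{\re w>0\} \]
is nonempty. All cohomology will have rational coefficients.

Let $GL=\bigcup_rGL_r(\C)$, and let $\theta\in H^{2n-1}(GL)$ be the primitive class that takes the value $1$ on a generator of $\pi_{2n-1}(GL)\cong\Z$. Suppose that $E=E_0\oplus E_1$ is a finite-dimensional $\Z/2$-graded complex vector space, and that $D$ is a continuous family of odd endomorphisms of $E$, parametrized by $Y$ and invertible over $\Omega$. Then $E_0$ and $E_1$ have a common dimension $r$. After choosing bases, the block $D_+\co E_0\to E_1$ gives a map $\Omega\to GL_r(\C)\subset GL$. Define
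\[ c(D)=\delta(D_+^*\theta)\in H^{2n}(Y,\Omega), \]
where $\delta$ is the connecting homomorphism. This does not depend on the bases, since $GL_r(\C)$ is connected. It has the following properties.
\begin{itemize}
\item[(a)] $c(D)$ is unchanged by homotopies through families that are invertible over $\Omega$.
\item[(b)] $c(D\oplus D')=c(D)+c(D')$.
\item[(c)] $c(D)=0$ if $D$ is invertible over all of $Y$.
\item[(d)] $c(D)=0$ if $\dim E<2n$.
\end{itemize}
Here (b) holds because $\theta$ is primitive, which also gives $(g_1g_2)^*\theta=g_1^*\theta+g_2^*\theta$ for pointwise products of maps to $GL$. For (c), note that $D_+^*\theta$ extends over $Y$. For (d), the primitive classes of $GL_r(\C)$ lie in degrees at most $2r-1$.

A \emph{matrix factorization} of $w$ is such a family $d$ with $d^2=w\cdot\mathrm{id}_E$. It is automatically invertible over $\Omega$, so $c(d)$ is defined.

Suppose that $E$ and $E'$ have homogeneous bases, and that each basis element $e$ is assigned a real number $a(e)$, its \emph{level}. We say that a family of linear maps $E\to E'$ \emph{has shift at most $s$} if its matrix entry from $e$ to $e'$ vanishes identically unless $a(e')\leq a(e)+s$. Shifts add under composition, and an endomorphism with negative shift is nilpotent.

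\begin{lemma}\label{invariance}
Let $(E,d)$ and $(E',d')$ be matrix factorizations of $w$, with levels as above. Suppose that there are continuous families of even maps $f\co E\to E'$ and $g\co E'\to E$, and of odd endomorphisms $h$ of $E$ and $h'$ of $E'$, such that
\[ fd=d'f,\qquad gd'=dg,\qquad gf-1=dh+hd,\qquad fg-1=d'h'+h'd'. \]
If $f$ and $g$ have shift at most $\frac1{10}$, and $h$ and $h'$ have shift at most $-\frac45$, then $c(d)=c(d')$.
\end{lemma}

\begin{proof}
Let $E[1]$ be $E$ with the opposite grading, and define the cone $C=E[1]\oplus E'$ with
\[ d_C(e,e')=(-de,\,fe+d'e'). \]
Then $d_C^2=w$, and this remains true when $f$ is multiplied by any $s\in[0,1]$. By (a) and (b), $c(d_C)$ is the sum of $c(d')$ and the class of $(E[1],-d)$. The latter is defined by the block $-d_-\co E_1\to E_0$. The product $(-d_-)d_+=-w\cdot\mathrm{id}$ is null-homotopic as a map $\Omega\to GL$, because $w(\Omega)$ lies in a half-plane. Hence
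\[ c(d_C)=c(d')-c(d). \]

Define an odd endomorphism of $C$ by $k(e,e')=(he+ge',\,-h'e')$. Expanding and using the hypotheses gives
\[ d_Ck+kd_C=1+N,\qquad\text{where}\quad N(e,e')=(0,\,(fh-h'f)e). \]
Give the basis elements of $E[1]$ the levels $a(e)-\frac12$, and leave the levels on $E'$ unchanged. The components $h$ and $h'$ of $k$ have shift at most $-\frac45$, and the component $g$ now has shift at most $\frac1{10}-\frac12$. The map $N$ has shift at most $\frac1{10}-\frac45+\frac12=-\frac15$. So both $k$ and $N$ have negative shift.

For any continuous function $\sigma\co Y\to[0,\infty)$ we have
\[ (d_C+\sigma k)^2=(w+\sigma)+(\sigma N+\sigma^2k^2). \]
The second summand has negative shift and so is nilpotent. Thus $d_C+\sigma k$ is invertible wherever $w+\sigma\neq0$. Take $\sigma=s(1+|w|)$ with $0\leq s\leq1$. This gives a homotopy of families invertible over $\Omega$, which begins at $d_C$ and ends at a family invertible over all of $Y$. By (a) and (c), $c(d_C)=0$.
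\end{proof}

For $\kappa\in\C^n$, let $\iota_\kappa$ be contraction with $\kappa$ on the exterior algebra $\Lambda^*\C^n$, and let $\iota_\kappa^*$ be its Hermitian adjoint. Then $\iota_\kappa^*$ has degree $1$ and square zero, and $\iota_\kappa\iota_\kappa^*+\iota_\kappa^*\iota_\kappa=|\kappa|^2$. Let $\tau_0$ be the orientation class in $H^{2n}(\C^n,\C^n\setminus\{0\})$.

\begin{lemma}\label{koszul}
Let $\kappa\co Y\to\C^n$ be continuous and nowhere zero on $\Omega$. Let $d=\sum_{j\geq0}d_j$ be a matrix factorization of $w$ on $\Lambda^*\C^n$, where $d_j$ has degree $2j-1$ and $d_0=\iota_\kappa$. Then $c(d)=\pm\kappa^*\tau_0$ in $H^{2n}(Y,\Omega)$.
\end{lemma}

\begin{proof}
Separating the equation $d^2=w$ by degree shows that $\sum_{i+j=m}d_id_j$ equals $w$ for $m=1$ and vanishes for all other $m$. Hence $(\sum_js^jd_j)^2=sw$. For $0\leq s\leq1$ put
\[ D_s=\sum_{j\geq0}s^jd_j+(1-s)\iota_\kappa^*. \]
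Then
\[ D_s^2=sw+(1-s)|\kappa|^2+(1-s)\sum_{j\geq1}s^j(d_j\iota^*_\kappa+\iota_\kappa^*d_j). \]
The last sum strictly raises degree, so it is nilpotent. Over $\Omega$ the scalar $sw+(1-s)|\kappa|^2$ has positive real part. So $D_s$ is invertible over $\Omega$, and $c(d)=c(D_1)=c(D_0)$.

The family $D_0=\iota_\kappa+\iota_\kappa^*$ is the pullback by $\kappa$ of Clifford multiplication on $\C^n$. On the unit sphere, the even-to-odd block of Clifford multiplication generates $\pi_{2n-1}(GL)$ \cite{ABS}. Its class in $H^{2n}(\C^n,\C^n\setminus\{0\})$ is therefore $\pm\tau_0$, and the lemma follows by naturality.
\end{proof}

\section{The Floer complex with two local systems}\label{floer}

Rescale $\omega$ so that $I_\omega=I_\mu$, and assume that $\W$ is nonconstant. We will apply Section \ref{mf} with
\[ Y=\T\times\T,\qquad w(x,y)=\W(x)-\W(y). \]
The diagonal $\Delta\subset Y$ is disjoint from $\Omega=\{\re w>0\}$. Let $\tau\in H^{2n}(Y,\Omega)$ be the image of its Thom class in $H^{2n}(Y,Y\setminus\Delta)$.

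\subsection{Standard properties}\label{standard}
We recall the facts about monotone Floer theory that we need. The construction is due to Oh \cite{Oh93}; for local systems and signs see \cite{Cho}, \cite[Section 2]{Sh}, \cite{CHL} and \cite{Za}.

Call a compactly supported Hamiltonian $H\co[0,1]\times M\to\R$ \emph{nondegenerate} if $\phi_H^1(L)$ is transverse to $L$. Let $E(H)$ be the complex vector space spanned by those time-one chords $\gamma$ of $H$ from $L$ to $L$ that are trivial in $\pi_1(M,L)$. Its dimension is at most the number of points of $\phi_H^1(L)\cap L$.

A half-disk $v$ capping $\gamma$ determines an action $\mathcal{A}(\gamma,v)=\int_0^1H_t(\gamma(t))\,dt-\int v^*\omega$ and an index $\mu(\gamma,v)\in\Z$. Changing $v$ by a disk $A$ changes these by $-I_\omega(A)$ and $-I_\mu(A)$ respectively. Since $L$ is orientable, the parity of the index gives a $\Z/2$-grading on $E(H)$. Since $I_\omega=I_\mu$, the number
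\[ a(\gamma)=\mathcal{A}(\gamma,v)-\mu(\gamma,v) \]
is independent of $v$. We take it as the level of $\gamma$.

Let $u\co\R\times[0,1]\to M$ be a finite-energy solution of Floer's equation for a possibly $s$-dependent Hamiltonian $H^s$, with boundary on $L$. Suppose that $u$ runs from $\gamma_-$ to $\gamma_+$ and has Fredholm index $m$. Cap $\gamma_+$ by gluing $u$ to a cap of $\gamma_-$. The indices of the two capped chords then differ by $m$, and nonnegativity of the energy gives
\begin{equation}\label{energy}
a(\gamma_+)\leq a(\gamma_-)+m+\int_\R\|\partial_sH^s\|_{\infty}\,ds.
\end{equation}

Choose paths in $L$ from a base point to the endpoints of all chords. These close up the two boundary arcs of $u$, with their boundary orientations, to loops $\partial_0u$ and $\partial_1u$. We count $u$ with its sign and with the weight $x(\partial_0u)\,y(\partial_1u)$. Each of the counts below is finite by monotonicity, so it gives a matrix of regular functions on $Y$. For generic almost complex structures the following hold.

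\begin{itemize}
\item[(F1)] The count $d_H$ of index one strips modulo translation is odd and satisfies $d_H^2=\pm w$. The two terms of $w$ come from disks of Maslov index two bubbling off the two boundary components. The sign is a universal convention, and after multiplying all differentials by $\sqrt{-1}$ if necessary we take $d_H^2=w$.

\item[(F2)] For nondegenerate $H$ and $H'$, counting index zero solutions for monotone interpolations $H+\beta(s)(H'-H)$ gives even maps $f\co E(H)\to E(H')$ and $g\co E(H')\to E(H)$ that commute with the differentials. There are odd maps $h,h'$ with $gf-1=d_Hh+hd_H$ and $fg-1=d_{H'}h'+h'd_{H'}$. These count index $-1$ solutions in one-parameter families of interpolations, in which the cutoff function has total variation at most $2$. No bubbling affects these identities: a bubble lowers the index of the remaining strip by at least two, and the resulting moduli spaces are empty.

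\item[(F3)] Let $H$ be a sufficiently small multiple of the standard extension of a Morse function on $L$ to a Weinstein neighborhood, cut off to have compact support. Then the chords are the critical points, and $\mu$ for the constant cap is the Morse index. For suitable almost complex structures, the index one strips of small energy correspond, with signs, to the rigid negative gradient lines of a given Morse--Smale metric \cite{Fl}, \cite{Oh96}.
\end{itemize}

\subsection{Invariance and computation of the class}

\begin{prop}\label{constant}
The class $c(d_H)\in H^{2n}(Y,\Omega)$ is the same for all nondegenerate $H$ and all regular choices of almost complex structure.
\end{prop}

\begin{proof}
Suppose first that $\|H-H'\|_\infty\leq\frac1{10}$. By (\ref{energy}), the maps $f$ and $g$ of (F2) have shift at most $\frac1{10}$, and the maps $h$ and $h'$ have shift at most $-1+\frac2{10}=-\frac45$. Lemma \ref{invariance} gives $c(d_H)=c(d_{H'})$.

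Any two nondegenerate Hamiltonians are joined by a finite sequence of nondegenerate Hamiltonians in which consecutive terms differ by at most $\frac1{10}$. Indeed, one can subdivide the line segment between them finely and perturb the intermediate points.
\end{proof}

\begin{prop}\label{thom}
For every nondegenerate $H$ we have $c(d_H)=\pm\tau$.
\end{prop}

\begin{proof}
Identify $L$ with $(\R/2\pi\Z)^n$, and let $x_1,\ldots,x_n$ and $y_1,\ldots,y_n$ be the resulting coordinates on the two factors of $Y$. By Proposition \ref{constant} we may take $H$ as in (F3), for the function $\sum_j\cos\vartheta_j$ and the flat metric. The critical points correspond to subsets of $\{1,\ldots,n\}$, so $E(H)=\Lambda^*\C^n$, graded by Morse index.

The level of a critical point $p$ is $H(p)-\operatorname{ind}(p)$. As $H$ is small, (\ref{energy}) shows that $d_H$ lowers the Morse index by at most one. Since $d_H$ is odd, we can write $d_H=\sum_{j\geq0}d_j$ with $d_j$ of degree $2j-1$.

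A strip from $p$ to $p'$ that contributes to $d_0$ has energy $H(p)-H(p')$, which is small. By (F3), $d_0$ is the Morse differential. The two boundary arcs of such a strip follow the gradient line in opposite directions, so the coefficients are in the local system $x/y$. The Morse complex is the tensor product of the Morse complexes of the $n$ circle factors. With a suitable choice of orientations and base paths we therefore have
\[ d_0=\iota_\kappa,\qquad\kappa(x,y)=(1-x_1/y_1,\ldots,1-x_n/y_n). \]
The map $\kappa$ is a holomorphic submersion with $\kappa^{-1}(0)=\Delta$, so $\kappa^*\tau_0=\tau$. Now apply Lemma \ref{koszul}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainpair}]
Admissibility says that $\Gamma\times\Gamma'$ is a relative cycle in $(Y,\Omega)$, and $\langle\tau,\Gamma\times\Gamma'\rangle=\pm\Gamma\cdot\Gamma'\neq0$. By Proposition \ref{thom}, $c(d_H)\neq0$ for every nondegenerate $H$. Property (d) then gives $\dim E(H)\geq2n$. A Hamiltonian that displaced $L$ would be nondegenerate and would have $E(H)=0$.
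\end{proof}

\section{The fibers of the superpotential}\label{fibersect}

Let us say that a Laurent polynomial is \emph{unlinked} if all of its admissible pairs have intersection number zero. By (\ref{nocrit}) and Theorem \ref{mainpair}, the superpotential of a displaceable monotone torus has no critical points and is unlinked.

The admissible pairs that we construct will come from cycles that bound in the ambient algebraic torus. The following lemma shows that such cycles suffice.

\begin{lemma}\label{hodge}
Let $F$ be a smooth subvariety, of pure dimension $d\geq1$, of an algebraic torus $G$. Suppose that the intersection form of $F$ vanishes on
\[ K=\ker\big(H_d(F;\Q)\to H_d(G;\Q)\big). \]
Then the intersection form of $F$ vanishes identically, and $p_g(F)=0$.
\end{lemma}

\begin{proof}
We use Deligne's mixed Hodge theory \cite{De}. Identify $H_d(F)$ with $H^d_c(F)$ by Poincar\'e duality, and let $j\co H_c^d(F)\to H^d(F)$ be the natural map. The intersection form is $(\xi,\xi')\mapsto\langle j\xi,\xi'\rangle$, where the brackets denote the perfect pairing between $H^d(F)$ and $H_c^d(F)$.

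Let $I\subset H^d(F)$ be the image of $j$, and let $J\subset H^d(F)$ be the image of $H^d(G)$. The weights of $H_c^d(F)$ are at most $d$, while $H^d(G)$ is pure of weight $2d>d$. Therefore $I\cap J=0$. The annihilator of $J$ is $K$, and the annihilator of $I$ is the radical of the intersection form. So $K$ and the radical together span $H_d(F)$, and the form vanishes identically.

Now let $\eta$ be a holomorphic $d$-form on a smooth projective compactification $\bar F$, and put $B=\bar F\setminus F$. The class of $\eta$ lies in the $d$th step of the Hodge filtration. That step is zero in $H^d(B;\C)$, because $\dim B<d$. So $[\eta]$ lifts to a class $\xi\in H^d(\bar F,B;\C)=H_c^d(F;\C)$. Then
\[ \int_{\bar F}\eta\wedge\bar\eta=\langle j\xi,\bar\xi\rangle=0, \]
which forces $\eta=0$.
\end{proof}

\begin{prop}\label{fibers}
Let $\W\co\T\to\C$ be a nonconstant unlinked Laurent polynomial in $n\geq2$ variables, and let $t$ be a regular value. Then the intersection form of $F_t=\W^{-1}(t)$ vanishes, and $p_g(F_t)=0$.
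\end{prop}

\begin{proof}
There is a finite set $\Sigma\subset\C$ such that $\W$ is a locally trivial smooth fibration over $\C\setminus\Sigma$ \cite{Ve}. Suppose first that $t\notin\Sigma$. Let $\alpha$ and $\beta$ be $(n-1)$-cycles in $F_t$, with $\beta=\partial B$ for a chain $B$ in $\T$. By Lemma \ref{hodge} it is enough to show that $\alpha\cdot\beta=0$.

Choose $r$ so large that the open disk $U=\{|\zeta|<r\}$ contains $t$, $\Sigma$ and $\W(B)$. Consider the following two embedded paths in $\C\setminus\Sigma$.
\begin{itemize}
\item The path $\ell'$ runs inside $U$ from $t$ to $-r$, and continues along the real axis to $-2r$.
\item The path $\ell$ runs horizontally from $2r+ir$ to $ir$, then around the left half of $\partial U$ to $-ir$, and then horizontally to $2r-ir$.
\end{itemize}
They meet only at $-r$, where they cross transversely. Trivialize $\W$ over a contractible neighborhood of the tree $\ell\cup\ell'$, with fiber $F_t$. Put
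\[ \Gamma=\ell\times\alpha,\qquad\Gamma'=B+\ell'\times\beta. \]
Then $\partial\Gamma'$ is a copy of $\beta$ in $F_{-2r}$.

We have $\re\W=2r$ on $\partial\Gamma$ and $\re\W<r$ on $\Gamma'$. We also have $\re\W\geq-r$ on $\Gamma$ and $\re\W=-2r$ on $\partial\Gamma'$. So the pair is admissible. The path $\ell$ avoids $U$, so $\Gamma$ is disjoint from $B$. Hence $\Gamma\cdot\Gamma'=\pm\alpha\cdot\beta$, and this is zero because $\W$ is unlinked.

Finally suppose that $t\in\Sigma$ is a regular value. Then $\W$ is a product near any compact subset of $F_t$. Any two cycles in $F_t$ can therefore be moved to a nearby fiber $F_{t'}$ with $t'\notin\Sigma$, without changing their intersection number. So the intersection form of $F_t$ vanishes, and Lemma \ref{hodge} gives $p_g(F_t)=0$.
\end{proof}

If $L$ is displaceable then every value of $\W$ is regular, so this proves Theorem \ref{mainfibers}(i).

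\section{Lagrangian tori in $\C^n$}\label{cn}

Proposition \ref{fibers} gives no information when $\W=zP$. The nonzero fibers are then open subsets of $\T_0$, the zero fiber is $\C^*\times\{P=0\}$, and all of these have zero intersection form whatever $P$ is. A different admissible pair is needed to see the hypersurface $\{P=0\}$. It is obtained from the thimbles of the critical locus that appears when $z$ is allowed to vanish.

\begin{prop}\label{homog}
Let $P$ be a Laurent polynomial on $\T_0=(\C^*)^{n-1}$, where $n\geq3$. Suppose that $\W=zP$ has no critical points on $\T=\C^*\times\T_0$ and is unlinked. Then $V=\{P=0\}$ is smooth, its intersection form vanishes, and $p_g(V)=0$.
\end{prop}

\begin{proof}
The critical points of $\W$ are the points at which $P=0$ and $dP=0$. So $0$ is a regular value of $P$. Let $\alpha$ and $\beta$ be $(n-2)$-cycles in $V$, with $\alpha=\partial A$ and $\beta=\partial B$ for chains $A,B$ in $\T_0$. By Lemma \ref{hodge} it is enough to show that $\alpha\cdot\beta=0$.

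Write $D_\rho$ for the closed disk of radius $\rho$ in $\C$. Choose a relatively compact open set $V'\subset V$ containing $\alpha$ and $\beta$, and a tubular neighborhood $\Phi\co V'\times D_\ep\to\T_0$ with
\[ \Phi(v,0)=v,\qquad P(\Phi(v,\zeta))=\zeta. \]
We work first in $\hat\T=\C\times\T_0$, to which $\W$ extends. Define $n$-chains
\begin{align*}
\hat\Gamma&=\{(\bar\zeta,\Phi(v,\zeta))\mid v\in\alpha,\ \zeta\in D_\ep\},\\
\hat\Gamma'&=\{(-\bar\zeta,\Phi(v,\zeta))\mid v\in\beta,\ \zeta\in D_\ep\}.
\end{align*}
We have $\W=|\zeta|^2$ on $\hat\Gamma$ and $\W=-|\zeta|^2$ on $\hat\Gamma'$. In particular $\W=\ep^2$ on $\partial\hat\Gamma$ and $\W=-\ep^2$ on $\partial\hat\Gamma'$. In the coordinates $(v,\zeta,z)$, the two chains are the products of $\alpha$ and $\beta$ with the disks $\{z=\bar\zeta\}$ and $\{z=-\bar\zeta\}$. These disks meet transversely in one point, so
\begin{equation}\label{hatint}
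\hat\Gamma\cdot\hat\Gamma'=\pm\alpha\cdot\beta.
\end{equation}

We now move the two chains off the divisor $\{z=0\}$. For $0<\rho<\ep$ consider the $(n+1)$-chain
\[ Q=\{(\bar\zeta,\Phi(v,s\zeta))\mid v\in\alpha,\ \zeta\in D_\rho,\ 0\leq s\leq1\}. \]
Its boundary consists of three pieces: the part of $\hat\Gamma$ where $|\zeta|\leq\rho$, the chain $D_\rho\times\alpha$, and a chain on which $|z|=\rho$. The boundary of $D_\rho\times A$ consists of $D_\rho\times\alpha$ and a chain on which $|z|=\rho$. So for a suitable choice of signs in $C=\pm Q\pm D_\rho\times A$, the chain
\[ \Gamma=\hat\Gamma+\partial C \]
lies in $\{|z|\geq\rho\}\subset\T$. Using $\beta$ and $B$, and replacing $z$ by $-z$, we obtain in the same way a chain $\Gamma'=\hat\Gamma'+\partial C'$ in $\T$.

On $C$ and $C'$ we have $|z|\leq\rho$, and $|P|$ is bounded there independently of $\rho$. Choose $\rho$ so small that $|\W|<\ep^2$ on $C\cup C'$. Then $\re\W>-\ep^2$ on $\Gamma$ and $\re\W<\ep^2$ on $\Gamma'$. The boundaries of the two chains have not changed, so $(\Gamma,\Gamma')$ is admissible. Moreover $C$ and $C'$ are disjoint from both boundaries, so $\Gamma\cdot\Gamma'=\hat\Gamma\cdot\hat\Gamma'$. Since $\W$ is unlinked, (\ref{hatint}) gives $\alpha\cdot\beta=0$.
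\end{proof}

This proves Theorem \ref{mainfibers}(ii). Every compact subset of $\C^n$ is displaceable, so Theorem \ref{mainr6} follows on taking $n=3$.

\begin{proof}[Proof of Corollary \ref{edges}]
Suppose that no edge polynomial has a repeated root in $\C^*$. Since $V_L$ is smooth, $P$ is then nondegenerate with respect to its Newton polygon. The polygon is two-dimensional, so by \cite{Kh} the genus of $V_L$ equals the number of its interior lattice points. That number is positive, contrary to Theorem \ref{mainr6}.
\end{proof}

\begin{remark}
The construction in the proof of Proposition \ref{homog} also works for $n=2$. There $V$ is a finite set, and the intersection form is definite on the $0$-cycles of degree zero. So for a monotone torus in $\R^4$ the polynomial $P$ has at most one root in $\C^*$. This agrees with the Chekanov and Clifford tori, for which $P=1$ and $P=1+x$.
\end{remark}

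\begin{remark}
The conditions on shifts in Lemma \ref{invariance} cannot be dropped. Take $\W=z(1+x^3+y^2)$, and let $\kappa$ be as in the proof of Proposition \ref{thom}. Write $w=\sum_j\kappa_jw_j$ with the $w_j$ regular. Contraction with $(\kappa_j)$ plus exterior multiplication by $(w_j)$ is a matrix factorization of $w$. On $\Delta$ the $w_j$ are, up to sign, the logarithmic derivatives of $\W$. As $\W$ has no critical points, the $\kappa_j$ and $w_j$ generate the unit ideal. Each of them acts null-homotopically, so the factorization is contractible. Its class is nevertheless $\pm\tau$ by Lemma \ref{koszul}, and $\tau\neq0$ by Proposition \ref{homog}, since $\{1+x^3+y^2=0\}$ has genus one.
\end{remark}

\section{A general criterion for nondisplaceability}\label{newton}

It remains to prove Theorem \ref{mainnewton}. We use the usual residue construction of a holomorphic form on the fibers of a Laurent polynomial. It is ordinarily applied under a nondegeneracy assumption, so we check that none is needed.

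\begin{prop}\label{residue}
Let $\W$ be a Laurent polynomial in $n\geq2$ variables whose Newton polytope contains the origin in its interior. Then $p_g(F_t)\geq1$ for all but finitely many $t$.
\end{prop}

\begin{proof}
By resolution of singularities there is a smooth projective variety $X$, containing $\T$ as a dense open subset, on which $\W$ extends to a morphism $X\to\C P^1$. Let
\[ \Theta=\frac{dx_1}{x_1}\wedge\cdots\wedge\frac{dx_n}{x_n}. \]
Up to sign this form does not depend on the choice of monomial coordinates. We claim that any pole of $\Theta$ along a prime divisor $Z\subset X$ is simple, and that $\W$ then has a pole along $Z$ as well.

The homomorphism $\ord_Z$ on the lattice of monomials is a multiple of a primitive one. We may therefore choose coordinates with $\ord_Zx_1=k\geq0$ and $\ord_Zx_j=0$ for $j\geq2$. If $e$ is a local equation for $Z$ at a general point, then
\[ \Theta=k\,\frac{de}{e}\wedge\frac{dx_2}{x_2}\wedge\cdots\wedge\frac{dx_n}{x_n}+(\text{a regular form}). \]
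So $\Theta$ has at most a simple pole. It has one only if $k>0$ and the restrictions of $x_2,\ldots,x_n$ to $Z$ are algebraically independent.

Suppose that this is the case, and write
\[ \W=\sum_{m\geq m_0}x_1^m\W_m(x_2,\ldots,x_n),\qquad\W_{m_0}\neq0. \]
Because the origin is interior to the Newton polytope, $m_0<0$. By algebraic independence, $\W_{m_0}$ does not vanish identically on $Z$. Hence $\ord_Z\W=km_0<0$, which proves the claim.

For all but finitely many $t\in\C$, the fiber $\bar F_t$ of $X\to\C P^1$ is smooth and reduced, and has no component in $X\setminus\T$. It is then a smooth projective compactification of the nonempty variety $F_t$. By the claim, the form $\Theta/(\W-t)$ has a simple pole along $\bar F_t$ and no other poles. Its residue is a holomorphic $(n-1)$-form on $\bar F_t$. This form is nonzero, since $\Theta$ has no zeros on $\T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainnewton}]
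By Proposition \ref{residue}, $\W$ has a regular value $t$ with $p_g(F_t)\geq1$. By Proposition \ref{fibers}, $\W$ is not unlinked. The conclusion now follows from Theorem \ref{mainpair}.
\end{proof}

\begin{remark}\label{period}
Suppose that $M$ is closed and monotone and that $L$ is displaceable. By Theorem \ref{mainnewton}, some nonzero integral linear function is nonnegative on the exponents of $\W$. Only the monomials on which this function vanishes can contribute to the constant term of a power of $\W$. Tonkonog \cite{To} proved that for $d\geq2$ the constant term of $\W^d$ is $d!$ times the genus zero descendant invariant $\langle\psi^{d-2}\,\mathrm{pt}\rangle$ of $M$, summed over classes of Chern number $d$. So these invariants of the $2n$-manifold $M$ would have to be computed by a Laurent polynomial in fewer than $n$ variables.
\end{remark}

\end{document}
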